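\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\ol}{\overline}
\newcommand{\bw}{\operatorname{bw}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\St}{\operatorname{St}}
\renewcommand{\phi}{\varphi}

\title{Computing branch-width in minor-closed classes from tangle-tree duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use tangle-tree duality to show that branch-width, and with it the largest order of a tangle, can be computed in polynomial time in every proper minor-closed class of graphs. This extends the theorem of Seymour and Thomas for planar graphs. Our approach is to relax the tangle axioms to linear equations, and to show that in the absence of a fixed minor polynomially many of these equations suffice.
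\end{abstract}

\section{Introduction}

Tangles were introduced by Robertson and Seymour~\cite{GMX} to describe the highly connected parts of a graph by the way in which they orient its separations of low order. Two theorems carry most of their theory, the tree-of-tangles theorem and the tangle-tree duality theorem. Elbracht, Kneip and Teegen~\cite{EKT} showed how to derive the first from the abstract form~\cite{DO} of the second, which makes duality the more basic of the two. Its original instance is this:

\begin{THM}[Tangle-tree duality~\cite{GMX}]\label{thm:duality}
Let $G$ be a graph with at least two edges and let $k\ge2$. Then $G$ has either a tangle of order $k+1$ or a branch-decomposition of width at most~$k$, but not both.
\end{THM}

The theorem does not tell us how to find out which alternative holds. In general this is NP-hard~\cite{ST}. For fixed $k$ it takes polynomial time~\cite{OS}, and the problem is fixed-parameter tractable even for arbitrary connectivity functions~\cite{KO}. For unbounded $k$ the main positive result is the `ratcatcher' of Seymour and Thomas~\cite{ST} from 1994, which computes the branch-width of planar graphs in polynomial time.

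How far planarity can be relaxed has remained open. The closest result is due to Thilikos and Wiederrecht~\cite{TW}, who approximate branch-width up to an additive constant in classes that exclude both a toroidal and a projective-planar graph as minors. To our knowledge no exact polynomial algorithm was known even for graphs on the torus, or for graphs that become planar when one vertex is deleted. In this paper we answer the question for all minor-closed classes:

\begin{THM}\label{thm:main}
For every graph $H$ there is a polynomial-time algorithm that computes the branch-width of any graph with no $H$ minor.
\end{THM}

Thus, unless $\mathrm P=\mathrm{NP}$, branch-width is computable in polynomial time in a minor-closed class if and only if that class does not contain all graphs. Since $\bw(G)\le\tw(G)+1\le\frac32\bw(G)$ whenever $\bw(G)\ge2$~\cite{GMX}, we also obtain an estimate for tree-width whose factor, unlike that in~\cite{FHL}, does not depend on~$H$:

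\begin{COR}
In every proper minor-closed class, the number $\tw(G)+1$ can be approximated within a factor of $3/2$ in polynomial time.
\end{COR}

The degree of the polynomial in Theorem~\ref{thm:main} depends on $H$, and we give no bound for it. The algorithm determines the width; it does not output a decomposition.

Our method is to insert a third, linear, statement between the two sides of the duality theorem. A tangle evaluates integer functions on $E(G)$ in a locally additive way, and the mere existence of such an evaluation rules out a branch-decomposition. So we only have to decide whether a system of linear equations is solvable. This system is exponentially large. We shall show that the boundary of each tripartition in a well-chosen decomposition can be assembled from pieces of polynomially many types. It will then suffice to keep one piece of each type.

Several ingredients have precursors. Encoding a tangle on a surface by sums along curves goes back to the slopes of Robertson and Seymour~\cite{GMXI}, and measuring a region by a sum along its boundary is used by Park and Phillips~\cite{PP}. Our choice of decomposition follows Mazoit and Thomass\'e~\cite{MT}, and its analysis uses the shifting argument of~\cite{BD,DO}. We take the splitting of a graph along titanic sets from Korhonen and Oum~\cite{KO}, and the tree-cotree technique from Eppstein~\cite{Epp}.

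The paper is organised as follows. Section~\ref{sec:defs} collects definitions and the results we quote. In Section~\ref{sec:additive} we view tangles as additive functions, and in Section~\ref{sec:unbreakable} we reduce to graphs without balanced separations of small order. Section~\ref{sec:tight} studies extremal decompositions of arbitrary graphs, and Section~\ref{sec:surface} shows that their tripartitions are simple when drawn on a surface. In Section~\ref{sec:surrogates} we construct the pieces, and in Section~\ref{sec:proof} we prove Theorem~\ref{thm:main}.

\section{Terminology and background}\label{sec:defs}

Graphs $G=(V,E)$ are finite and simple unless we say otherwise. We discard isolated vertices of the graphs whose branch-width we consider.

\subsection{Tangles and branch-decompositions (see \cite{GMX})}

For $A\subseteq E$ let $\ol A=E\sm A$, and let $V(A)$ be the set of ends of edges in~$A$. The \emph{boundary} of $A$ is $\partial A=V(A)\cap V(\ol A)$, and its \emph{order} is $f(A)=|\partial A|$. The function $f$ is symmetric and submodular.

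A \emph{branch-decomposition} is a tree with all degrees $1$ or $3$ whose set of leaves is~$E$. Each of its edges \emph{displays} two complementary subsets of~$E$, and each inner node displays a tripartition of~$E$. Its \emph{width} is the largest order of a displayed set. The least such width is $\bw(G)$. The same definitions apply to any symmetric submodular function in place of~$f$.

A \emph{tangle of order $k+1$}, for $k\ge2$, calls one of $A,\ol A$ \emph{small} and the other \emph{big} whenever $f(A)\le k$, in such a way that singletons are small and no three small sets cover~$E$. In particular, a set of order at most $k$ that is covered by two small sets is small.

We call $G$ \emph{$(q,\theta)$-unbreakable} if $f(A)\le\theta$ implies that $|A|\le q$ or $|\ol A|\le q$. If moreover $|E|>3q$, then calling the side with at most $q$ edges small defines the \emph{majority tangle} $\tau_0$, of order $\theta+1$.

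\subsection{Titanic sets (see \cite{KO})}

A set $A\subseteq E$ is \emph{titanic} if it is not the disjoint union of three, possibly empty, sets of order less than~$f(A)$. For $A$ of bounded order this can be tested, and a violating tripartition found, in polynomial time~\cite{KO}. We write $f\lhd A$ for the function obtained from $f$ by merging the elements of $A$ into one.

\begin{LEM}[\cite{GGRW,KO}]\label{lem:titanic}
If $\emptyset\ne A\subsetneq E$ is titanic, $f(A)\le k$ and $\bw(f)\le k$, then $\bw(f\lhd A)\le k$.
\end{LEM}

We shall also use that graphs with a bounded number of labelled roots are well-quasi-ordered by the minor relation that keeps the roots distinct~\cite{GMXXIII}.

\subsection{Near-embeddings (see \cite{GMXVI,DKMW})}

A \emph{near-embedding} of a graph in a surface places some of its vertices, the \emph{surface vertices}, at distinct points. It writes the graph as an edge-disjoint union of subgraphs that meet only in surface vertices. To each subgraph it assigns a closed disc, which contains precisely the surface vertices of that subgraph and has them on its boundary. Distinct discs meet only in surface vertices.

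Some pairwise disjoint subgraphs are \emph{vortices}. A vortex whose surface vertices are $\omega_1,\dots,\omega_m$, in this order around its disc, comes with a path-decomposition $X_1,\dots,X_m$ such that $\omega_i\in X_i$. All other subgraphs are \emph{cells} and have at most three surface vertices. Edges drawn in the surface count as cells.

We need the local form of the excluded minor structure theorem.

\begin{THM}[\cite{GMXVI}; see \cite{DKMW} for this form and \cite{KW,GKR} for the algorithm]\label{thm:structure}
For every graph $H$ there are integers $a\ge1$ and $\theta\ge3a+4$ with the following property. Let $G$ have no $H$ minor, and let $\tau$ be a tangle of order $\theta+1$ in $G$, given by a membership test. Then one can find in polynomial time a set $Z$ of at most $a$ vertices and a near-embedding of $G-Z$ in a surface of Euler genus at most~$a$ such that
\begin{itemize}
\item there are at most $a$ vortices, and their decompositions have adhesion at most~$a$;
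\item if $X$ is the vertex set of a cell or a part of the decomposition of a vortex, then the set of edges with both ends in $X\cup Z$ is small in~$\tau$.
\end{itemize}
\end{THM}

If $G$ is $(q,\theta)$-unbreakable and $\tau=\tau_0$, then each such $X$ has at most $c:=2q+2a+3$ vertices.

\section{Tangles as additive functions}\label{sec:additive}

Call a function $w\colon E\to\Z$ \emph{$k$-measurable} if all its level sets $\{w\ge t\}$ have order at most~$k$. A tangle $\tau$ of order $k+1$ assigns to such a function the value
\[ \tau(w):=\max\{t\in\Z : \{w\ge t\}\text{ is big}\}. \]

\begin{LEM}\label{lem:additive}
If $w$, $w'$ and $w+w'$ are $k$-measurable, then $\tau(w+w')=\tau(w)+\tau(w')$.
\end{LEM}
\begin{proof}
Let $t=\tau(w)$ and $t'=\tau(w')$. The set $\{w+w'>t+t'\}$ is covered by the small sets $\{w>t\}$ and $\{w'>t'\}$, so it is small. Likewise $\{w+w'<t+t'\}$ is small.
\end{proof}

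Conversely, let $\beta$ be any rational function on the $k$-measurable functions that is additive in this sense, vanishes on the indicators of single edges and has $\beta(1_E)=1$. If there were a branch-decomposition of width at most $k$, then adding up along it would give $\beta(1_E)=0$. By Theorem~\ref{thm:duality}, such a $\beta$ therefore exists if and only if a tangle of order $k+1$ does. It is this linear system that we shall reduce to polynomial size.

\section{Reduction to unbreakable graphs}\label{sec:unbreakable}

In this section we prepare our graph for an application of Theorem~\ref{thm:structure} to its majority tangle.

\begin{LEM}\label{lem:unbreakable}
For every $\theta$ there is a $q\ge\theta$ such that, given $G$, one can compute in polynomial time a list of $(q,\theta)$-unbreakable minors of $G$ with the following property. For all $k\ge2q$ we have $\bw(G)\le k$ if and only if all these minors have branch-width at most~$k$.
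\end{LEM}
\begin{proof}
Consider a graph $F$ with a set $S$ of at most $\theta$ roots. Let the order of $X\subseteq E(F)$ be the number of vertices in $V(X)$ that are roots or lie in $V(E(F)\sm X)$. Call $(F,S)$ titanic if $E(F)$ has no tripartition into sets of order less than~$|S|$. Deleting an edge, or contracting an edge that does not join two roots, increases the order of no part of a tripartition. So every rooted graph with a titanic rooted minor is titanic, and a minor-minimal titanic minor of a titanic graph can be found greedily. By well-quasi-ordering, these minimal graphs have at most $q_0$ edges, for some $q_0=q_0(\theta)\ge1$. Put $q=3^\theta q_0$.

Suppose that $f(A)\le\theta$ and $|A|,|\ol A|>q$ for some~$A$. We can find such a set by trying all possible boundaries and solving a subset-sum problem for the sizes of their bridges. As long as one of the two sides is not titanic, replace it with the largest part of a violating tripartition. This lowers the order. After at most $\theta$ steps both $A$ and $\ol A$ are therefore titanic, and both have more than $q_0$ edges.

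Obtain $G_1$ from $G$ by replacing $A$, rooted at $\partial A$, with a minimal titanic minor~$A'$. Define $G_2$ in the same way for~$\ol A$. If $\partial A=\emptyset$ these are simply the two sides, and clearly $\bw(G)\le k$ if and only if $\bw(G_1),\bw(G_2)\le k$. Otherwise merging $A'$ in $G_1$ yields $f\lhd A$. By Lemma~\ref{lem:titanic}, and since all subsets of $A'$ have order at most $2q_0\le k$, we have $\bw(G_1)\le k$ if and only if $\bw(f\lhd A)\le k$. The same holds for $G_2$ and $f\lhd\ol A$. By Lemma~\ref{lem:titanic} and by gluing decompositions, $\bw(G)\le k$ if and only if both $f\lhd A$ and $f\lhd\ol A$ have branch-width at most~$k$.

We delete parallel edges, which does not affect these inequalities, and recurse on $G_1$ and~$G_2$. The quantity $\max(1,|E|-2q_0)$ for $G$ is at least the sum of its values for $G_1$ and~$G_2$, so the recursion has linear size.
\end{proof}

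\section{Tight decompositions}\label{sec:tight}

In this section $G$ is an arbitrary graph. A branch-decomposition $T$ is \emph{tight} if the sequence $(\dots,n_2,n_1,n_0)$ is lexicographically minimal, where $n_j$ counts the edges of $T$ that display sets of order~$j$. A tight decomposition has width $\bw(G)$. We first show that it cannot be improved locally.

\begin{LEM}\label{lem:surgery}
Let $A_1,\dots,A_r$, with $r\in\{2,3\}$, be the partition displayed by an edge or a node of a tight decomposition~$T$, and let $m=\max_i f(A_i)$. Split each $A_i$ into two, possibly empty, parts, and let $T_0$ be a tree with degrees $1$ and $3$ whose leaves are these $2r$ parts. Then $T_0$ displays a set of order at least~$m$.
\end{LEM}
\begin{proof}
Suppose not. Call a set $X\subseteq A_i$ \emph{split} if it is displayed by $T$ and meets both parts of~$A_i$. Keeping the shape of $T_0$, choose the parts so that all sets displayed by $T_0$ have order less than $m$ and as few sets as possible are split.

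We claim that $f(X\cap Y)<f(X)$ whenever $X\subseteq A_i$ is split and $Y$ is a part of~$A_i$. If not, move all of $X$ into~$Y$. This affects only those edges of $T_0$ that separate the two parts of~$A_i$. Such an edge displays a set $U$ with $U\cap A_i=Y$, and
\[ f(U\cup X)\le f(U)+f(X)-f(X\cap Y)\le f(U). \]
So no order increases. The set $X$ is no longer split, and since the sets displayed by $T$ are nested, no new set becomes split. This contradiction proves the claim.

Now attach to each leaf $Y\subseteq A_i$ of $T_0$ the branch of $T$ for $A_i$, restricted to the leaves in~$Y$. After pruning and suppressing nodes of degree~$2$ we have a branch-decomposition~$T'$. Every $A_i$ of order $m$ is split, as otherwise $T_0$ would display it. So the largest order $m'$ of a split set is at least~$m$. By the claim, each edge of $T'$ of order at least $m'$ displays a set inside some $A_i$ that is displayed by $T$ and is not split. Thus $n_{m'}$ has decreased and no $n_j$ with $j>m'$ has increased, contrary to the choice of~$T$.
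\end{proof}

Applied to edges, this shows that displayed boundaries are held together from outside:

\begin{LEM}\label{lem:anchors}
Let $A$ be displayed by a tight decomposition, and let $Z$ be a set of at most $a$ vertices. Then $\partial A\sm Z$ contains a set of at most $2a+1$ \emph{anchors} such that each of its other vertices is joined to an anchor by a path in $G-Z$ with no inner vertex in~$\partial A$.
\end{LEM}
\begin{proof}
Take as anchors a maximal subset of $\partial A\sm Z$ in which no two vertices are joined by such a path. Suppose it contains disjoint sets $P_1,P_2$ of size $a+1$. A \emph{bridge} of $\partial A\cup Z$ is an edge with both ends in this set, or the set of edges incident with one component of $G-(\partial A\cup Z)$. Let $X$ be the union of the bridges incident with~$P_1$. Then $V(X)$ avoids $P_2$ and $V(\ol X)$ avoids~$P_1$.

Each of $X$, $X\cap A$, $X\sm A$, $\ol X\cap A$ and $\ol X\sm A$ is a union of bridges. Its boundary therefore lies in $\partial A\cup Z$ and misses $P_1$ or~$P_2$. So all five sets have order less than $f(A)$, contradicting Lemma~\ref{lem:surgery}.
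\end{proof}

For nodes we need a definition. Given $Y\subseteq A$, call the vertices in $V(Y)\cap V(A\sm Y)$ \emph{shared}, and call the other vertices of $V(Y)\cap\partial A$ \emph{private}. We say that $Y$ is a \emph{$\sigma$-patch} of $A$ if it has at most $\sigma$ shared and more than $18\sigma$ private vertices. Disjoint subsets of $A$ have disjoint sets of private vertices.

\begin{LEM}\label{lem:patches}
Let $A_1,A_2,A_3$ be displayed by a node of a tight decomposition, and let $\sigma\ge0$. Then some $A_i$ does not contain $48$ disjoint $\sigma$-patches.
\end{LEM}
\begin{proof}
Suppose that each does. Pick one of the $48$ patches $Y_i\subseteq A_i$ independently and uniformly for each $i$, and let $P_i$ be its set of private vertices. For $i\ne j$ the probability that $|P_i\cap P_j|>|P_j|/8$ is at most $7/48$. We may therefore choose the $Y_i$ so that this happens for none of the six ordered pairs.

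Let $\{i,j,l\}=\{1,2,3\}$. A vertex that is not shared by $Y_i$ contributes the same amount to $f(A_j\cup Y_i)+f(A_l\cup Y_i)$ as to $f(A_j)+f(A_l)$. Hence there is a $t(i)\ne i$ with $f(A_{t(i)}\cup Y_i)\le f(A_{t(i)})+\sigma$. We shall move each $Y_i$ to $A_{t(i)}$.

Fix $j$, and let $B$ be the union of $A_j$ with some, possibly none, of the $Y_i$ with $t(i)=j$. By submodularity $f(B)\le f(A_j)+2\sigma$. Let $O=V(Y_j)\cap V(B\sm A_j)$. A vertex of $O$ is shared by one of the three patches or private for two of them, one being~$Y_j$. So $|O|\le|P_j|/4+3\sigma$. When we remove $Y_j$ from $B$, the vertices of $P_j\sm O$ leave the boundary, and only vertices of $O$ or vertices shared by $Y_j$ can enter it. Thus
\[ f(B\sm Y_j)\le f(A_j)+2\sigma-|P_j|+2|O|+\sigma\le f(A_j)-|P_j|/2+9\sigma<f(A_j). \]
Also $f(Y_j)\le|P_j|+\sigma<f(A_j)$, because $A_j$ has a second patch.

Form $T_0$ from a central node with three branches. The $j$th branch starts with $A_j\sm Y_j$ and adds the $Y_i$ with $t(i)=j$ one at a time. This tree contradicts Lemma~\ref{lem:surgery}.
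\end{proof}

\section{Tripartitions on the surface}\label{sec:surface}

From now on we fix $H$, the numbers $a,\theta$ from Theorem~\ref{thm:structure}, and $q$ from Lemma~\ref{lem:unbreakable}. All \emph{constants}, including those hidden in $O(1)$, depend only on~$H$. Let $G$ be a $(q,\theta)$-unbreakable graph with more than $3q$ edges and no $H$ minor. Let $Z$ and a near-embedding be given by Theorem~\ref{thm:structure} for~$\tau_0$. By unbreakability, $G-Z$ has at most $2q+1$ components.

Our aim in this section is to cut the surface recursively along lines that meet a given tripartition only boundedly often.

\subsection{A triangulation}

We draw a graph $D$ in the surface. Each of its \emph{nodes} has a \emph{bag} of vertices of $G-Z$.
\begin{itemize}
\item Each surface vertex $v$ gives a node $x_v$ with bag $\{v\}$.
\item For each cell, join the nodes of its surface vertices pairwise along the boundary of its disc. For each component of the cell add a node inside the disc, with the vertex set of this component as its bag, and join it to the nodes of the surface vertices in that bag.
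\item For each vortex, draw a path $y_1\dots y_m$ in its disc, give $y_i$ the bag $X_i$, and join it to~$x_{\omega_i}$. Add a \emph{hub} with empty bag adjacent to all the~$y_i$. If there is no vortex, add one isolated hub.
\end{itemize}
The hubs and the nodes $y_i$ are \emph{special}. Now add edges, allowing loops and parallel edges and lowering the genus if necessary, until every face is a disc of length at most three. We call the faces \emph{triangles} and write $\cT$ for the set of all of them.

For $v\in V\sm Z$ let $T_v$ consist of the nodes whose bag contains $v$, together with the edges between them that were drawn before this last step. Let $\St(v)$ be the set of triangles incident with a node of~$T_v$. For each $e\in E$ fix a node $p(e)$ whose bag contains the ends of $e$ outside~$Z$, taking a hub if there are none. For each node $x$ fix a triangle $\Delta(x)$ incident with it. The construction has the following properties.

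\begin{enumerate}[(D1)]
\item Each $T_v$ is connected, and any two of its nodes have distance at most $4$ in~$D$. Its nodes other than $x_v$ have degree at most $3$ in~$T_v$.
\item Bags have at most $c$ vertices. The bag of a non-special node is non-empty and connected in~$G$.
\item Let $P$ be a $u$--$v$ path in $G-Z$. If $P$ uses no edge of a vortex, then $D$ contains a walk from $T_u$ to $T_v$ in which all but $O(1)$ edges join nodes $x_w,x_{w'}$ of inner vertices $w,w'$ of~$P$. Otherwise there are such walks from both $T_u$ and $T_v$ to hubs.
\end{enumerate}
For (D3), note that consecutive surface vertices on $P$ have adjacent nodes if the segment between them lies in a cell. In the second case follow $P$ from either end up to its first edge in a vortex.

Fix an edge $e_0\in E$. For each $v\in V\sm Z$ choose an edge $\rho(v)$ at~$v$. For each node $x$ put $\rho(x)=\rho(v)$ for some $v$ in its bag, and put $\rho(x)=e_0$ if the bag is empty.

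A \emph{colouring} is a partition $\cA=(A_1,A_2,A_3)$ of $E$ into possibly empty sets, where the edges in $A_i$ have colour~$i$. Write $S_i=\partial A_i\sm Z$ and $S=S_1\cup S_2\cup S_3$. All edges at a vertex outside $S\cup Z$ have the same colour, which we call the colour of that vertex. A node $x$ receives the colour of $\rho(x)$. It is \emph{busy} if it is special or its bag meets~$S$, and \emph{quiet} otherwise. By (D2), all vertices in the bag of a quiet node have the colour of that node.

An edge of $D$ is \emph{active} if it has a busy end or its ends have different colours. The \emph{perimeter} of a set $W\subseteq\cT$ is the number of active edges that have a triangle of $W$ on exactly one side. A set $A\subseteq E$ is identified with the colouring $(A,\ol A,\emptyset)$. Perimeters with respect to $A_i$ are at most those with respect to~$\cA$.

\subsection{Cutting along short curves}

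The following is a version of the tree-cotree argument~\cite{Epp}. For $M\subseteq E(D)$ let $F_M$ be the graph on $\cT$ in which each edge of $M$ joins the triangles on its two sides.

\begin{LEM}\label{lem:cotree}
Let $M\subseteq E(D)$, and let $R$ be a non-empty set of nodes. Let $h(x)$ be the least number of edges of $M$ on a walk from $R$ to~$x$, and let $h(e)$ be the larger value of $h$ at the ends of~$e$. Then $F_M$ has a maximal spanning forest in which the fundamental cut of each edge $e$ has at most $(a+|R|)(2h(e)+1)$ edges.
\end{LEM}
\begin{proof}
Obtain $D'$ from $D$ by identifying the nodes of $R$ and contracting all edges outside~$M$. Let $B$ be a breadth-first search tree of $D'$ rooted at~$R$. We work over $\mathbb F_2$. The cuts of $F_M$ are the restrictions to $M$ of the boundaries of sets of triangles. They therefore form a subspace of the cycle space of $D'$, of codimension at most $a+|R|-1$.

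In particular no non-empty cut of $F_M$ lies in~$B$, so $F_M-B$ has the same components as~$F_M$. Let $B'$ be a maximal spanning forest of $F_M-B$ of maximum total weight~$h$. The two spaces have dimensions $|B'|$ and $|M|-|B|$, so at most $a+|R|-1$ edges of $M$ lie outside $B\cup B'$.

The fundamental cut of $e\in B'$ thus has at most $a+|R|$ edges outside $B$, and by the choice of $B'$ each has weight at most~$h(e)$. The cut is the sum of the fundamental cycles of these edges with respect to~$B$, and each of these cycles has length at most $2h(e)+1$.
\end{proof}

For the rest of this section let $\cA$ be displayed by a node of a tight decomposition of~$G$. Let $U$ consist of the anchors of $A_1,A_2,A_3$ and one vertex from each component of $G-Z$. Let $R$ consist of the hubs and one node of $T_u$ for each $u\in U$. Then $|R|=O(1)$.

Call a node \emph{$i$-marked} if it is special or its bag meets $V(A_i)$, and call an edge of $D$ \emph{$i$-marked} if one of its ends is. Let $h(x)$ be the least number of active edges on a walk from $R$ to~$x$. Define $h_i(x)$ in the same way for $i$-marked edges.

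\begin{LEM}\label{lem:near}
There is a constant $r\ge1$ such that, for every colour $i$ and every node $x$,
\begin{enumerate}[(i)]
\item some walk with at most $r$ active edges joins $x$ to $R$ or to some $T_s$ with $s\in S_i$;
\item $h(x)\le r$, or $h_i(x)\le r$, or $x$ is quiet and has colour~$i$.
\end{enumerate}
\end{LEM}
\begin{proof}
Call a walk \emph{short} if it has $O(1)$ active edges, and \emph{$i$-short} if it has $O(1)$ $i$-marked edges. The walks that (D3) provides for a path are short if the path has no inner vertex in~$S$. They are $i$-short if it has no inner vertex in $V(A_i)$. We follow up to three paths in turn, link their walks by (D1), and stop as soon as we reach~$R$.

We may assume that $x$ is not special. Pick a vertex in its bag, from $S$ if $x$ is busy. If $x$ is quiet, follow a shortest path in $G-Z$ from this vertex to $S\cup U$. The resulting walk is short, and it is $i$-short unless $x$ has colour~$i$. Unless we have stopped, we are now at some $T_s$ with $s\in S\sm U$.

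If $s\notin S_i$, then $s\in S_j$ for some $j\ne i$, and no edge at $s$ has colour~$i$. Follow the path from $s$ to an anchor of $A_j$ up to its next vertex $s'$ in $S\cup U$. This gives a walk that is both short and $i$-short. If $s'\notin U$, then $s'\in S\sm S_j\subseteq S_i$. This proves~(i).

Finally, from a vertex of $S_i$ follow its path to an anchor of~$A_i$. Either all inner vertices of this path lie outside $S$ and have colour~$i$, or none of them lies in $V(A_i)$. So this last walk is short or $i$-short, which proves~(ii).
\end{proof}

\begin{LEM}\label{lem:radius}
The function $h$ is bounded by a constant.
\end{LEM}
\begin{proof}
Put $\sigma=a+4c(a+|R|)(2r+3)$. Suppose that the maximum of $h$ is very large. We find $48$ disjoint $\sigma$-patches in each $A_i$, contrary to Lemma~\ref{lem:patches}.

Fix $i$, and let $B'$ be the forest that Lemma~\ref{lem:cotree} provides for the set $M$ of $i$-marked edges. For $W\subseteq\cT$ put $Y(W)=\{e\in A_i:\Delta(p(e))\in W\}$. Let $v\in V(A_i)\sm Z$. If $\St(v)$ meets both $W$ and $\cT\sm W$, then an edge of the cut of $F_M$ given by $W$ has an end in~$T_v$. So if this cut has at most $2(a+|R|)(2r+3)$ edges, then there are at most $\sigma-a$ such vertices~$v$, and $Y(W)$ has at most $\sigma$ shared vertices. Every $s\in S_i$ with $\St(s)\subseteq W$ is private. It therefore suffices to find $48$ disjoint sets $W$ with such small cuts, each meeting $\St(s)$ for more than $19\sigma$ vertices $s\in S_i$.

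The function $h$ changes by at most $1$ along an edge and by at most $4$ on each~$T_s$. By Lemma~\ref{lem:near}(i) we can thus find as many vertices $s\in S_i$ as we like for which the values of $h$ on the $T_s$ exceed $r+1$ and are pairwise as far apart as we like. Each $\St(s)$ lies in a single component of~$F_M$. If these components are all distinct, we take unions of components as our sets~$W$.

Otherwise $B'$ contains a path $e_1,e_2,\dots$ between two of these sets $\St(s)$, which we traverse from the lower value of $h$ to the higher. Let $m_j$ be an $i$-marked end of $e_j$ in~$D$. The nodes $m_j$ and $m_{j+1}$ lie on a common triangle, so they are equal or adjacent. For every $t$ in a long interval above $r$, let $j(t)$ be the first index with $h(m_{j(t)})=t$ and $h(m_{j(t)+1})=t+1$. These indices increase with~$t$.

Quiet $i$-marked nodes have colour~$i$, and $m_{j(t)}m_{j(t)+1}$ is active. Hence one of its ends, $x$ say, is busy. As $h(x)>r$, the node $x$ is not special. Its bag is therefore connected and meets both $S$ and $V(A_i)$, so it contains a vertex $s_t\in S_i$. Moreover $h_i(x)\le r$ by Lemma~\ref{lem:near}(ii). Hence the fundamental cut of $e_{j(t)}$ has at most $(a+|R|)(2r+3)$ edges.

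Delete from $B'$ the edges $e_{j(t)}$ for $49$ values of $t$ that are sufficiently far apart. Vertices $s_t,s_{t'}$ with $|t-t'|\ge6$ are distinct, so the $48$ components between the deleted edges are sets $W$ as required.
\end{proof}

A \emph{hierarchy} on a set $W\subseteq\cT$, its \emph{top}, is a family of sets obtained by splitting $W$ into two non-empty sets and continuing in this way down to singletons. We write $P_1,P_2$ for the two sets into which a member $P$ is split.

\begin{LEM}\label{lem:hierarchy}
There is a constant $b$ with the following property. If $k\ge600c$ and $f(A_i)\le k$ for all~$i$, then there are at most $600$ hierarchies whose tops partition~$\cT$ and each of whose members has perimeter at most $b$ and contains $\St(v)$ for at most $k/100$ vertices $v\in S$.
\end{LEM}
\begin{proof}
Apply Lemma~\ref{lem:cotree} to the set of active edges. By Lemma~\ref{lem:radius} all fundamental cuts of the resulting forest have bounded size, and the forest has maximum degree at most three. Split $\cT$ first into the components of this forest. Then root each component, and recursively split off the subtrees above a root one at a time. This gives a hierarchy on $\cT$ with bounded perimeters.

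Let each $v\in S$ put weight $1$ on one triangle of $\St(v)$. The total weight is at most $3k$, and no triangle gets more than $3c\le k/200$. Repeatedly take a minimal member of the hierarchy whose remaining triangles weigh more than $k/200$, and remove these triangles. They weigh at most $k/100$. After fewer than $600$ steps the rest weighs at most $k/200$. Restrict the hierarchy to each removed set and to the rest. Every set so obtained is a Boolean combination of at most $600$ of its members, and so has bounded perimeter.
\end{proof}

\section{Surrogates}\label{sec:surrogates}

We now record a set $A\subseteq E$ by its boundary, in a way that allows us to exchange the part of this boundary over a set of triangles for another of the same type.

\subsection{Cochains}

Let $\Gamma$ be the graph on the disjoint union of $V(D)$, $V\sm Z$ and $E$ with the following edges:
\begin{itemize}
\item the edges of $D$;
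\item a \emph{spoke} $xv$ whenever $v$ is in the bag of $x$;
\item a \emph{link} $p(e)e$ for each $e\in E$;
\item an \emph{incidence} $ve$, directed from $v$ to~$e$, whenever $v\notin Z$ is an end of~$e$.
\end{itemize}
Direct the other edges arbitrarily. We \emph{locate} each edge of $D$ at one of its triangles. We locate the spokes at~$x$, and the links and incidences of all $e$ with $p(e)=x$, at~$\Delta(x)$. Only $O(1)$ edges of $\Gamma$ are located at any one triangle.

A \emph{cochain} is a function $\psi\colon E(\Gamma)\to\Z$. It is a \emph{coboundary} if it records the differences, head minus tail, of a function on $V(\Gamma)$. Fix a spanning tree of $\Gamma$, and for $e\in E$ let $w_\psi(e)$ be the signed sum of $\psi$ along the path in this tree from $e_0$ to~$e$. For $A\subseteq E$ let $\phi_A$ be the coboundary of $1_A\circ\rho$, where $\rho(e)=e$ for $e\in E$. Then $w_{\phi_A}=1_A-1_A(e_0)$, and $\phi_{A_1}+\phi_{A_2}+\phi_{A_3}=0$ for every colouring. We write $\phi_A|W$ for the cochain that agrees with $\phi_A$ on the edges located in $W\subseteq\cT$ and vanishes elsewhere.

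Since every $T_v$ is connected, the rational cycle space of $\Gamma$ is spanned by
\begin{enumerate}[(C1)]
\item the boundaries of the triangles of $D$;
\item the cycles $xyv$ with $xy\in E(T_v)$;
\item the cycles $p(e)ve$ with $v\notin Z$ an end of $e$;
\item at most $a$ further cycles of $D$.
\end{enumerate}
The signed sums of $\psi$ along these cycles are its \emph{checks}. They all vanish if and only if $\psi$ is a coboundary.

The vertices in $Z$ are not seen by the surface, and we treat them by a different device. For each $z\in Z$ enumerate the edges at $z$ as $e_1,\dots,e_d$. The \emph{moments} of $\psi$ at $z$ are
\[ \sum_{i=1}^d\bigl(w_\psi(e_i)-w_\psi(e_1)\bigr)\,i^j\qquad(0\le j\le2q). \]
Checks and moments are linear in~$\psi$.

Finally we need a substitute for the order. Given a non-negative function $\chi$ on the triples $(v,e,s)$, where $ve$ is an incidence and $s=\pm1$, put
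\[ \|\psi\|_\chi=\sum_{v\in V\sm Z}\ \sum_{s=\pm1}\ \max_{e\ni v}\ \bigl(s\,\psi(ve)-\chi(v,e,s)\bigr)^+ \]
and $\|\psi\|=\|\psi\|_0$. Note that $\|\psi+\psi'\|_{\chi+\chi'}\le\|\psi\|_\chi+\|\psi'\|_{\chi'}$.

\subsection{Exchanging pieces of a boundary}

Let $A\subseteq E$ and $W\subseteq\cT$. The cochain $\phi_A$ vanishes on the incidences at all vertices outside~$\partial A$. At $v\in\partial A\sm Z$ it takes only the values $0$ and $s_v$, for some sign~$s_v$. Call such a vertex \emph{inner} if $\St(v)\subseteq W$, and \emph{divided} if $\St(v)$ meets both $W$ and $\cT\sm W$. Let $n(W)$ be the number of inner vertices. Let $\chi_W$ be the indicator of the triples $(v,e,s_v)$ for which $v$ is divided and $ve$ is located in~$W$.

A cochain $\psi$ is a \emph{surrogate} for $(A,W)$ if it has the same checks and moments as $\phi_A|W$ and satisfies $\|\psi\|_{\chi_W}\le n(W)$. These checks and moments, together with $\chi_W$ and $n(W)$, form the \emph{type} of $(A,W)$. Whether $\psi$ is a surrogate depends only on the type and can be tested in polynomial time.

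Clearly $\phi_A|W$ is a surrogate. The negatives of the surrogates for $(A,W)$ are those for $(\ol A,W)$. If $W$ has bounded perimeter, then only $O(1)$ vertices are divided, since each of them lies in the bag of an end of an active edge between $W$ and $\cT\sm W$. Hence in this case
\begin{equation}\label{eq:norm}
\|\psi\|\le n(W)+O(1)
\end{equation}
for every surrogate~$\psi$.

\begin{LEM}\label{lem:sum}
If $W_1,W_2$ are disjoint, then the sum of surrogates for $(A,W_1)$ and $(A,W_2)$ is a surrogate for $(A,W_1\cup W_2)$.
\end{LEM}
\begin{proof}
Let $W=W_1\cup W_2$. Checks and moments add up. The functions $\chi_{W_1}$ and $\chi_{W_2}$ have disjoint supports. Their sum exceeds $\chi_W$ only on triples $(v,e,s_v)$ for which $v$ is inner for $W$ but for neither~$W_i$, and there only by~$1$. The number of these vertices is $n(W)-n(W_1)-n(W_2)$.
\end{proof}

A surrogate for $(A,\cT)$ is a coboundary, but it need not come from a set. Nor does its definition bound the order at the vertices of $Z$ directly. The next lemma shows that the moments make up for this.

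\begin{LEM}\label{lem:measurable}
\begin{enumerate}[(i)]
\item If $\psi$ is a coboundary, then $w_\psi$ is $(\|\psi\|+a)$-measurable.
\item If $\psi$ is a surrogate for $(A,\cT)$, then $w_\psi$ is $f(A)$-measurable.
\end{enumerate}
\end{LEM}
\begin{proof}
Write $w=w_\psi$, $L_t=\{w\ge t\}$ and $f_0(X)=|\partial X\sm Z|$. A vertex $v\notin Z$ lies in $\partial L_t$ for as many $t$ as the difference between the largest and the least value of $w$ on its edges. This difference is at most the contribution of $v$ to $\|\psi\|$. Hence $\sum_tf_0(L_t)\le\|\psi\|$, which gives~(i).

For (ii) we have $\sum_tf_0(L_t)\le f_0(A)$. If $f_0(L_t)\le f_0(A)-a$ for all $t$, we are done. Otherwise all but one of the $L_t$ have $f_0(L_t)<a$, and thus order less than $2a\le\theta$. For every integer $y$, unbreakability therefore applies to $L_y$ or to $L_{y+1}$. In either case one of the sets $\{w>y\}$ and $\{w<y\}$ has at most $q$ elements.

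Let $z\in Z\sm\partial A$ have edges $e_1,\dots,e_d$. The moments of $\phi_A$ at $z$ vanish, and hence so do those of~$\psi$. So the sequence $u_i=w(e_i)-w(e_1)$ is orthogonal to all polynomials in $i$ of degree at most~$2q$. It has at most $q$ positive or at most $q$ negative terms, so it changes sign at most $2q$ times. Some polynomial of degree at most $2q$ thus has the sign of $u_i$ at every $i$ with $u_i\ne0$. This forces $u=0$.

So $z$ lies in no $\partial L_t$, and $f(L_t)\le f_0(A)+|\partial A\cap Z|=f(A)$ for all~$t$.
\end{proof}

\begin{LEM}\label{lem:list}
One can compute in polynomial time a list $\cL$ of triples $(\psi_1,\psi_2,\psi_3)$ of cochains with sum zero that has the following property. Let $\cA$ be a colouring, and let $W$ be the top of a hierarchy whose members have perimeter at most $2b$ with respect to~$\cA$. Then $\cL$ contains a triple in which each $\psi_i$ is a surrogate for $(A_i,W)$. For $|W|\le1$ it contains the triple $(\phi_{A_i}|W)_{i}$.
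\end{LEM}
\begin{proof}
We first show that the types of the pairs $(A,W)$ of perimeter at most $2b$ lie in a set that can be listed in polynomial time. Call a busy node a \emph{border node} if it lies on triangles both in $W$ and outside~$W$. There are at most $4b$ of these.

The number $n(W)$, the $O(1)$ moments and the checks (C4) are polynomially bounded integers. Every other check of $\phi_A|W$ has absolute value at most~$3$. As $\phi_A$ is a coboundary, such a check can be non-zero only if its cycle contains two edges of the support of $\phi_A$, one located in $W$ and one outside. This never happens for (C3). For (C1) it means that an active edge of the triangle lies between $W$ and $\cT\sm W$.

For a cycle $xyv$ in (C2), recall that $\phi_A$ vanishes on the spokes at quiet nodes and on the spoke $x_vv$. The edge $xy$ is located at a triangle incident with both $x$ and~$y$. So some spoke of the cycle lies in the support and is located on the other side of $W$ from~$xy$. Its node is a border node other than~$x_v$. By (D1) and (D2) there are only $O(1)$ such cycles. In all, $O(1)$ checks are non-zero.

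There are $O(1)$ divided vertices~$v$. The triangles of $\St(v)$ are connected to each other across the edges at nodes of~$T_v$, and all these edges are active. So $W\cap\St(v)$ is determined by at most $2b$ edges and by whether one given triangle lies in~$W$. This leaves polynomially many possibilities for~$\chi_W$.

Now start $\cL$ with all triples of sum zero that take values in $\{-1,0,1\}$ and are supported on the edges located at a single triangle. Suppose that for some triple of listed types no member of $\cL$ is a triple of surrogates, but the sum of two members is. Then add this sum to~$\cL$. This process ends after polynomially many steps, and each step increases the bit length of the entries by at most one. The assertion follows from Lemma~\ref{lem:sum} by induction along the hierarchy.
\end{proof}

\section{A linear system of polynomial size}\label{sec:proof}

Let $k_0\ge\max(2q,600c)$ be a sufficiently large constant, and let $k\ge k_0$. A \emph{term} is an entry of a triple in $\cL$ or the negative of such an entry. Let $\cW$ be the set of all $k$-measurable functions $w_\psi$ for which $\psi$ is a coboundary and a sum of at most $10^6$ terms. This set can be computed in polynomial time. We consider the following equations in rational unknowns $\beta(w)$, one for each $w\in\cW$:
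\begin{enumerate}[(E1)]
\item $\beta(w)+\beta(w')=\beta(w+w')$ whenever $w,w',w+w'\in\cW$;
\item $\beta(w)=\tau_0(w)$ whenever $w\in\cW$ is $\theta$-measurable.
\end{enumerate}

\begin{THM}\label{thm:linear}
The system \textup{(E1)}, \textup{(E2)} is solvable if and only if $G$ has a tangle of order $k+1$.
\end{THM}

For the proof we fix a solution $\beta$ and write $\lambda(\psi)=\beta(w_\psi)$. The cochains $\phi_A$ will usually not lie in the domain of~$\lambda$, so we evaluate them piece by piece.

A \emph{scheme} for a set $A$ of order at most $k$ consists of a union $\cH$ of at most $600$ hierarchies whose tops partition~$\cT$, together with a term $s(P)$ for each $P\in\cH$. We require that $P$ has perimeter at most $b$ with respect to~$A$, that $n(P)\le k/100$, and that $s(P)$ is a surrogate for $(A,P)$ which equals $\phi_A|P$ if $|P|=1$. Put $\delta(P)=s(P_1)+s(P_2)-s(P)$ for $|P|>1$. Then $\phi_A=\sum_{\text{tops}}s(P)+\sum_{|P|>1}\delta(P)$, and we define the \emph{value} of the scheme as
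\[ \lambda\Bigl(\sum_{\text{tops }P}s(P)\Bigr)+\sum_{|P|>1}\lambda(\delta(P)). \]

Here and in the next proof, $\lambda$ is only applied to sums of at most $10^6$ terms of the following two kinds.
\begin{enumerate}[(a)]
\item A sum of surrogates over a partition of $\cT$. It gives a $k$-measurable function by Lemmas~\ref{lem:sum} and~\ref{lem:measurable}(ii).
\item A coboundary that is a signed sum of surrogates for subsets of one $P\in\cH$, where these subsets have perimeter at most $2b$ and cover each triangle at most ten times. By~\eqref{eq:norm} its norm is at most $k/10+O(1)\le k-a$. So it gives a $k$-measurable function by Lemma~\ref{lem:measurable}(i).
\end{enumerate}
Thus $\lambda$ is defined on all these cochains, and by (E1) it is additive on them.

\begin{LEM}\label{lem:welldefined}
Any two schemes for $A$ have the same value.
\end{LEM}
\begin{proof}
Let the schemes be $(\cH,s)$ and $(\cH',s')$. For $P\in\cH$ and $Q\in\cH'$ the set $P\cap Q$ has perimeter at most $2b$, and so have the members of the hierarchy that $\cH$ induces on it. By Lemma~\ref{lem:list} we can choose a term $t(P\cap Q)$ that is a surrogate for $(A,P\cap Q)$. We let it depend only on the set $P\cap Q$, and let it equal $\phi_A|(P\cap Q)$ if $|P\cap Q|\le1$. Put
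\begin{align*}
\delta(P,Q)&=t(P_1\cap Q)+t(P_2\cap Q)-t(P\cap Q), & u(P,Q)&=\sum_{P'\subseteq P}\lambda(\delta(P',Q)),\\
\delta'(P,Q)&=t(P\cap Q_1)+t(P\cap Q_2)-t(P\cap Q), & u'(P,Q)&=\sum_{Q'\subseteq Q}\lambda(\delta'(P,Q')),
\end{align*}
where $P'$ and $Q'$ run over the members of $\cH$ and $\cH'$, respectively, that are not singletons.

We first show by induction that $u=u'$. If $P$ or $Q$ is a singleton, both vanish. Otherwise
\begin{align*}
u(P,Q)&=\lambda(\delta(P,Q))+\sum_iu'(P_i,Q)\\
&=\lambda(\delta(P,Q))+\sum_i\lambda(\delta'(P_i,Q))+\sum_{i,j}u'(P_i,Q_j)\\
&=\lambda\Bigl(\sum_{i,j}t(P_i\cap Q_j)-t(P\cap Q)\Bigr)+\sum_{i,j}u(P_i,Q_j).
\end{align*}
The symmetric calculation gives the same expression for $u'(P,Q)$.

From now on let $Q$ run over the tops of~$\cH'$. Put $d(P)=\sum_Qt(P\cap Q)-s(P)$, which vanishes for singletons. For $|P|>1$ we have
\[ \delta(P)+d(P_1)+d(P_2)-d(P)=\sum_Q\delta(P,Q). \]
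Applying $\lambda$ and summing over all such $P$ yields
\[ \sum_{|P|>1}\lambda(\delta(P))=\sum_{\text{tops }P}\lambda(d(P))+\sum_{\text{tops }P}\ \sum_Qu(P,Q). \]
Now add the $d(P)$ to $\sum_{\text{tops}}s(P)$ one at a time. Every intermediate sum is of kind~(a). So the value of $(\cH,s)$ is
\[ \lambda\Bigl(\sum_{P,Q}t(P\cap Q)\Bigr)+\sum_{P,Q}u(P,Q), \]
where both sums run over pairs of tops. Since $u=u'$, this is also the value of $(\cH',s')$.
\end{proof}

\begin{LEM}\label{lem:leaf}
Every scheme for a singleton $\{e\}$ has value $-1$ if $e=e_0$, and value $0$ otherwise.
\end{LEM}
\begin{proof}
Start with $\sum_{\text{tops}}s(P)$ and add the $\delta(P)$ from the tops downwards, until the sum is $\phi_{\{e\}}$. Every intermediate sum is a surrogate for $(\{e\},\cT)$, so it has norm at most~$2$. Hence every $\delta(P)$ has norm at most~$4$. As $\theta\ge a+4$, all these cochains give $\theta$-measurable functions. By (E2) and Lemma~\ref{lem:additive} for $\tau_0$, the value of the scheme is $\tau_0(w_{\phi_{\{e\}}})=-1_{\{e\}}(e_0)$.
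\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $\tau$ be a tangle of order $k+1$. Since $k\ge2q$, induction on the size shows that every set of at most $q$ edges is small in~$\tau$. So $\tau$ extends~$\tau_0$, and $\beta(w)=\tau(w)$ is a solution by Lemma~\ref{lem:additive}.

Conversely, suppose that there is a solution $\beta$ but no such tangle. By Theorem~\ref{thm:duality} a tight decomposition $T$ of $G$ has width at most~$k$. Consider an inner node of $T$, displaying $(A_1,A_2,A_3)$. Take the hierarchies from Lemma~\ref{lem:hierarchy}, and for each of their members a triple of surrogates from Lemma~\ref{lem:list}, using the exact restrictions for singletons. This gives schemes for $A_1$, $A_2$ and~$A_3$. As each triple has sum zero, (E1) shows that their three values add up to zero.

Sum this over all inner nodes of~$T$. An edge between two inner nodes contributes the value of a scheme for some set $A$ and that of a scheme for~$\ol A$. Negating all terms turns the second into a scheme for $A$ and negates its value. So by Lemma~\ref{lem:welldefined} the two contributions cancel. By Lemma~\ref{lem:leaf} the edges at the leaves contribute $-1$ in total. Thus $0=-1$, a contradiction.
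\end{proof}

Our main theorem now follows:

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to decide, for each $k\le|V|$, whether $\bw(G)\le k$. For $k<k_0$ we use the algorithm of Oum and Seymour~\cite{OS}, which takes polynomial time for fixed~$k$. For $k\ge k_0$ we may assume by Lemma~\ref{lem:unbreakable} that $G$ is $(q,\theta)$-unbreakable. If $G$ has at most $3q$ edges we use brute force.

Otherwise we compute a near-embedding by Theorem~\ref{thm:structure}, the list $\cL$ by Lemma~\ref{lem:list}, and the set~$\cW$. We then solve (E1) and (E2) by Gaussian elimination. By Theorems~\ref{thm:duality} and~\ref{thm:linear}, we have $\bw(G)\le k$ if and only if there is no solution.
\end{proof}

\end{document}
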